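\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cl}{Cl}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Perfect powers without modularity]{Perfect powers in elliptic divisibility sequences without modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Reynolds on perfect powers in elliptic divisibility sequences is given a proof which needs no Frey curves, modular forms or primitive divisor theorem. The exponent is bounded explicitly by comparing two estimates for the rank of a hyperelliptic Jacobian, one from $2$-descent and one from the product formula. The original hypothesis, that $2$ or $3$ divides the first term, is weakened to the first term being greater than $1$.
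\end{abstract}

\maketitle

\section{Introduction}

Since Bugeaud, Mignotte and Siksek \cite{BMS} determined the perfect powers among the Fibonacci numbers, the modular method has been a standard way to study powers in divisibility sequences. The sequences considered here come from a Weierstrass equation
\begin{equation} \label{we}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6, \qquad a_i \in \mathbb{Z},
\end{equation}
which need not be minimal. Our reference for elliptic curves is \cite{AEC}.

\begin{defn}
Suppose that (\ref{we}) defines an elliptic curve $E$ and that $P \in E(\mathbb{Q})$ has infinite order. For $m \ge 1$ write $x(mP)=A_m/B_m^2$ in lowest terms, with $B_m \ge 1$. Then $(B_m)$ is the \emph{elliptic divisibility sequence} generated by $P$.
\end{defn}

Everest, Reynolds and Stevens \cite{ERS} deduced from Faltings' theorem that, for each fixed $l>1$, only finitely many $B_m$ are $l$th powers. The remaining problem is to bound $l$. Reynolds \cite[Theorem 1.2]{Rey} did so when $2$ or $3$ divides $B_1$. He used Silverman's primitive divisor theorem \cite{Sil} and the Frey curves of Bennett and Dahmen \cite{BD}, and through the latter Mazur's isogeny theorem, modularity and level lowering. For $B_1>1$, finiteness has been obtained for the curves $y^2=x^3+D$ in \cite{Rey} and for $y^2=x(x^2+b)$ with $b>0$ by Alfaraj \cite{Alf}. Nowroozi and Siksek \cite{NS} obtained it, using Hilbert modular forms, when $B_1>1$, the discriminant is positive and $P$ lies on the identity component of $E(\mathbb{R})$. They removed the last two conditions assuming three conjectures on Galois representations and automorphic forms over number fields. The following theorem is unconditional and contains that of Reynolds.

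\begin{thm} \label{main}
If $B_1>1$ then $B_m$ is a perfect power for only finitely many $m$. If moreover $B_m=z^l$ with $z \in \mathbb{Z}$ and $l$ prime, then $l \le l_0$, where $l_0$ is given explicitly in terms of $E$ and $P$ by (\ref{l0}).
\end{thm}

The idea of the proof is that one perfect power produces too many rational points. If $B_m$ is an $l$th power then $m$ is forced to have a great many divisors. These give at least $l^2/8$ points of comparable height on a single curve $y^2=ux^l+1$ over a fixed number field. By the product formula, the points generate a subgroup of rank at least $l^2/600$ in the Jacobian. By $2$-descent the rank is $O(l \log l)$, so $l$ is bounded. Nothing deeper than the Mordell--Weil theorem enters this bound. As in all of the papers above, Faltings' theorem then deals with the finitely many remaining exponents.

Several ingredients are borrowed. The forced divisibility of $m$ and the use of division polynomials come from \cite{Rey}. Three-term identities like the one behind (\ref{fg}) go back to Siegel and are used in \cite{ERS,NS}, and our treatment of a fixed exponent is a variant of \cite{ERS}. Exhibiting more independent points than the rank allows is the strategy of Dem'janenko and Manin (see Section 5.2 of \cite{Ser}). Lemma \ref{gap} is a form of Mumford's gap principle \cite{Mum}. Explicit versions of that principle for general curves are due to Garcia-Fritz and Pasten \cite{GP} and to Yu, Yuan and Zhou \cite{YYZ}, who also combine it with sphere packing and rank bounds to count points. Those results are not used here, since for our curves a direct argument with polynomials suffices.

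\section{Valuations and heights in elliptic divisibility sequences}

We begin with two standard facts. Let $h$ be the absolute logarithmic height on $\bar{\mathbb{Q}}$. For non-constant $f \in \bar{\mathbb{Q}}(x)$ there are effectively computable $\eta>0$ and $c \ge 0$ such that
\begin{equation} \label{height}
\left| h\bigl(f(x(nP))\bigr)-\eta n^2 \right| \le c \quad \textrm{for all } n \ge 1
\end{equation}
(see VIII.5.6 and VIII.9.3 in \cite{AEC}, in whose notation $\eta=2\deg(f)\hat{h}(P)$). Next, for a prime $p$,
\begin{equation} \label{mult}
x(pQ)=\frac{\theta_p(x(Q))}{\psi_p^2(x(Q))},
\end{equation}
where $\theta_p=x^{p^2}+\cdots$ and $\psi_p^2=p^2x^{p^2-1}+\cdots$ lie in $\mathbb{Z}[x]$ and have no common root (Exercise 3.7 in \cite{AEC}). The polynomial $\psi_p^2$ has three simple roots if $p=2$, and $(p^2-1)/2$ double roots otherwise.

\begin{lem} \label{val}
Let $n,k \ge 1$ and let $q$ be a prime.
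\begin{enumerate}[(i)]
\item We have $B_n \mid B_{kn}$. If $q \mid B_n$ then $q^2 \mid B_{qn}$.
\item If $q^2 \mid B_n$, or if $q$ is odd and $q \mid B_n$, then $\ord_q(B_{kn})=\ord_q(B_n)+\ord_q(k)$.
\end{enumerate}
\end{lem}

\begin{proof}
The parameter $T=-x/y$ identifies the points of $E(\mathbb{Q}_q)$ which reduce to the identity with the formal group $\hat{E}(q\mathbb{Z}_q)$, and $\ord_q(T(nP))=\ord_q(B_n)$ when $q \mid B_n$ (VII.2.2 in \cite{AEC}, whose proof does not use minimality). Part (i) follows from $[k](T) \in kT+T^2\mathbb{Z}[[T]]$. Part (ii) holds because the formal logarithm is an isomorphism $\hat{E}(q^r\mathbb{Z}_q) \to q^r\mathbb{Z}_q$ for every integer $r>1/(q-1)$ (IV.6.4 in \cite{AEC}).
\end{proof}

\begin{lem} \label{many}
For any prime $p$, the number of primes dividing $B_{p^e}$ tends to infinity with $e$.
\end{lem}

\begin{proof}
Otherwise Lemma \ref{val} gives $B_{p^e}=O(p^e)$, and so $|x(p^eP)| \to \infty$ by (\ref{height}) with $f=x$. But then (\ref{mult}) gives $x(p^{e+1}P)/x(p^eP) \to p^{-2}<1$, which is absurd.
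\end{proof}

Let $p$ be a prime and $K$ a number field containing the roots of $\psi_p^2$. For a finite set $S$ of rational primes, let $\mathcal{O}_S$ be the ring of integers of $K$ with the primes in $S$ inverted. Call $S$ \emph{admissible} for $(p,K)$ if
\begin{itemize}
\item $S$ contains $2$, $p$ and the primes which ramify in $K$;
\item $\mathcal{O}_S$ is a principal ideal domain;
\item $\theta_p(\alpha)$ and $\alpha-\alpha'$ lie in $\mathcal{O}_S^*$ for all distinct roots $\alpha,\alpha'$ of $\psi_p^2$.
\end{itemize}
Such a set exists and can be computed.

\begin{lem} \label{root}
Let $S$ be admissible for $(p,K)$, let $\mathfrak{q}$ be a prime of $\mathcal{O}_S$ and let $\alpha$ be a root of $\psi_p^2$. Suppose that $Q \in E(K)$ and $pQ=nP$ with $n \ge 1$. Then $\ord_{\mathfrak{q}}(x(Q)-\alpha)$ is a multiple of $\ord_{\mathfrak{q}}(B_n)$, and of $2\ord_{\mathfrak{q}}(B_n)$ if $p=2$.
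\end{lem}

\begin{proof}
Put $v=\ord_{\mathfrak{q}}(x(Q)-\alpha)$ and assume that $v \ne 0$. The roots of $\psi_p^2$ lie in $\mathcal{O}_S$. If $v<0$ then the leading terms in (\ref{mult}) give $\ord_{\mathfrak{q}}(x(pQ))=v$. If $v>0$ then $\theta_p(x(Q))$ is a unit at $\mathfrak{q}$, as is $x(Q)-\alpha'$ for every other root $\alpha'$. So $\ord_{\mathfrak{q}}(x(pQ))$ is $-v$ if $p=2$ and $-2v$ otherwise. In each case $\ord_{\mathfrak{q}}(x(pQ))$ is negative, hence equal to $-2\ord_{\mathfrak{q}}(B_n)$.
\end{proof}

\section{The hyperelliptic curves $y^2=ux^l+1$}

Throughout this section $l>100$ is a prime. For $u \ne 0$ let $C_u$ be the smooth projective curve given by $y^2=ux^l+1$, and let $J_u$ be its Jacobian. There is a single point $\infty$ at infinity, and we identify a point $R$ of $C_u$ with the class of $(R)-(\infty)$ in $J_u$. Then $-(x,y)=(x,-y)$.

\subsection{An upper bound for the rank}

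For a number field $L$, let $L(S,2)$ be the group of classes in $L^*/L^{*2}$ which have even valuation at every prime not above $S$.

\begin{thm}[$2$-descent] \label{descent}
Let $K$ be a number field and $S$ a finite set of primes containing $2$. Let $F \in \mathcal{O}_S[x]$ have odd degree at least $3$, with leading coefficient and discriminant in $\mathcal{O}_S^*$. Write $K[x]/(F)$ as a product of fields $L_i$, and let $J$ be the Jacobian of $y^2=F(x)$. Then $J(K)$ is finitely generated and $J(K)/2J(K)$ embeds in $\prod_i L_i(S,2)$.
\end{thm}

\begin{proof}
Scaling $x$ and $y$ by units makes $F$ monic. The statement is then the Mordell--Weil theorem together with the usual descent map; see \cite{Sch} or Section 4 of \cite{Sto}.
\end{proof}

\begin{prop} \label{upper}
Let $K$ have degree $d$, let $S$ contain $2$ and the primes which ramify in $K$, and put $s=d(\#S+2)$. If $u \in \mathcal{O}_S^*$, $l \ge 2d$ and $l>\max S$, then
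\[
\rank J_u(K) \le 3sl\log_2 l.
\]
\end{prop}

\begin{proof}
The discriminant of $ux^l+1$ is $\pm l^lu^{l-1}$, so Theorem \ref{descent} applies with $S'=S \cup \{l\}$. Put $\sigma=\#S'$. Let $L$ be one of the $L_i$, with degree $D \le dl$ and discriminant $\Delta$ over $\mathbb{Q}$. It is unramified outside $S'$, so the standard bound for the different (III.2.6 in \cite{Neu}) gives
\[
|\Delta| \le \prod_{q \in S'}(qD)^D \le (l^3/2)^{D\sigma}.
\]
Every ideal class contains an integral ideal of norm at most $|\Delta|^{1/2}$, whence $\#\cl(L) \le |\Delta|\zeta_L(2) \le 2^D|\Delta|$. The $S'$-units of $L$ are generated by at most $D(\sigma+1)$ elements. Therefore
\[
\dim_{\mathbb{F}_2}L(S',2) \le D(\sigma+1)+\log_2\#\cl(L) \le D(2+3\sigma\log_2 l) \le 3D(\sigma+1)\log_2 l.
\]
The degrees $D$ add up to $dl$, and $d(\sigma+1)=s$.
\end{proof}

\subsection{A lower bound for the rank}

A relation in $J_1$ gives a polynomial identity of Pell type. We estimate its solutions using only the fact that a square has an even number of zeros in any disc.

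\begin{lem} \label{parity}
Let $F,U,V$ be polynomials over $\mathbb{C}_q$ or $\mathbb{C}$, with $F$ of odd degree and
\[
U^2-FV^2=W=\prod_j(x-x_j)^{n_j}, \qquad n=\deg W.
\]
Let $\rho>0$. Suppose that $F$ has an odd number of zeros in the disc $|x-x_1| \le r$, for $r=\rho$ in the case of $\mathbb{C}_q$ and for all $r \in [2\rho,3\rho]$ in the case of $\mathbb{C}$. Put
\[
\Pi=\prod_j\max(\rho,|x_1-x_j|)^{n_j}.
\]
Then $|U(x_1)|^2 \le \Pi$ over $\mathbb{C}_q$, and $|U(x_1)|^2 \le 100^n\Pi$ over $\mathbb{C}$.
\end{lem}

\begin{proof}
Over $\mathbb{C}_q$ use the multiplicative norm $\|\sum b_i(x-x_1)^i\|=\max|b_i|\rho^i$. The largest $i$ attaining the maximum is the number of zeros in the disc. If $\|W\|<\|U^2\|$ then this number is the same for $U^2$ and for $U^2-W=FV^2$, contrary to parity. Hence $|U(x_1)|^2 \le \|U^2\| \le \|W\|=\Pi$.

Over $\mathbb{C}$, Rouch\'e's theorem shows in the same way that for each $r \in [2\rho,3\rho]$ there is a $\xi$ with $|\xi-x_1|=r$ and $|U(\xi)|^2 \le |W(\xi)| \le 4^n\Pi$. We may assume that $U(x_1) \ne 0$ and write $U=U(x_1)\prod_k(1-\beta_k(x-x_1))$. There are at most $n/2$ factors, since the leading terms of $U^2$ and $FV^2$ cannot cancel. Thus
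\[
|U(x_1)|^2\prod_k\bigl|1-|\beta_k|r\bigr|^2 \le 4^n\Pi \quad \textrm{for all } r \in [2\rho,3\rho].
\]
Take logarithms and average over $r$. The result follows because
\[
\int_2^3\log|1-b\tau|\,d\tau \ge -\log 25 \quad \textrm{for all } b \ge 0.
\]
Indeed, for $b \le 1/4$ the integrand is at least $-\log 4$, and for $b>1/4$ the integral is at least $\log b+\int_{-1/2}^{1/2}\log|\tau|\,d\tau>-1-\log 8$.
\end{proof}

\begin{lem} \label{gap}
Let $H \ge l$. Let $R_j=(x_j,y_j)$, $1 \le j \le N$, be points of $C_1(\bar{\mathbb{Q}})$ such that the $x_j$ are distinct and $H \le h(x_j) \le 5H$. If $\sum n_jR_j=0$ in $J_1$ with $n_j \in \mathbb{Z}$, then
\[
l|n_i| \le 12\sum_j|n_j| \quad \textrm{for every } i.
\]
\end{lem}

\begin{proof}
Renumbering and changing the signs of some $y_j$, assume that $i=1$, that $n_1>0$ and that all $n_j \ge 0$. There is a function $U(x)+V(x)y$, with $U,V \in \bar{\mathbb{Q}}[x]$, whose divisor is $\sum n_j((R_j)-(\infty))$. After scaling, its norm is
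\[
U^2-(x^l+1)V^2=\prod_j(x-x_j)^{n_j}.
\]
Since $h(x_1)>0$ we have $y_1 \ne 0$. So the function vanishes at $(x_1,y_1)$ but not at $(x_1,-y_1)$, and adding the two values shows that $U(x_1) \ne 0$.

Work in a number field containing the $x_j$, the coefficients of $U$ and $V$, and the roots $\zeta$ of $x^l+1$. Fix a place, with absolute value extending the usual or the $q$-adic one on $\mathbb{Q}$, and put $\epsilon=\min(|l|,|l|^{-1})$. At a finite place distinct roots are at least $\epsilon$ apart, because $\zeta-\zeta'$ divides $l$. At an infinite place they are at least $2\sin(\pi/l) \ge 4\epsilon$ apart.

If some root has $|x_1-\zeta|<\epsilon$ then it is the only such root. In that case take $\rho=|x_1-\zeta|$, so that the discs in Lemma \ref{parity} contain exactly one root. Otherwise take $\rho=\max(1,|x_1|)$, so that they contain all $l$ roots. The factor of $\Pi$ with $j=1$ is $\rho^{n_1}$, and $\epsilon \le 1$, so in both cases Lemma \ref{parity} gives
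\[
2\log|U(x_1)| \le \sum_jn_j\bigl(\log^+|x_1|+\log^+|x_j|+\delta\bigr)-n_1\sum_{\zeta}\log^+\frac{\epsilon}{|x_1-\zeta|}.
\]
Here $\log^+=\max(0,\log)$, and $\delta$ is $0$ at finite places and $\log 200<6$ at infinite places.

Sum over all places with the weights which define $h$. The left side gives $0$ by the product formula. Since $\log^+(\epsilon w) \ge \log^+w+\log\epsilon$, each term of the sum over $\zeta$ gives at least $h(x_1-\zeta)-2\log l \ge h(x_1)-\log(2l^2)$. Hence
\[
ln_1\bigl(H-\log(2l^2)\bigr) \le (10H+6)\sum_jn_j.
\]
As $H \ge l>100$ we have $\log(2l^2) \le H/10$ and $6 \le H/10$, and the lemma follows.
\end{proof}

The next step adapts the familiar trace argument for the rank of a matrix close to the identity (see \cite{Alo}).

\begin{prop} \label{lower}
If $N \ge l^2/288$ in Lemma \ref{gap}, then the $R_j$ generate a subgroup of $J_1(\bar{\mathbb{Q}})$ of rank at least $l^2/600$.
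\end{prop}

\begin{proof}
Discard points so that $N=\lfloor l^2/288 \rfloor \ge l^2/300$. Let $\Lambda \subset \mathbb{Q}^N$ be the space spanned by the relations among the $R_j$, and let $(\pi_{ij})$ be the matrix of the orthogonal projection onto $\Lambda$. It is symmetric and idempotent, and each row is a rational multiple of a relation. By Lemma \ref{gap} and the Cauchy--Schwarz inequality,
\[
l^2\pi_{ii}^2 \le 144N\sum_j\pi_{ij}^2=144N\pi_{ii},
\]
so $\pi_{ii} \le 1/2$. The rank is $N-\dim\Lambda=N-\sum_i\pi_{ii} \ge N/2$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
We first fix some data depending only on $E$ and $P$. Let $p$ be a prime dividing $B_1$, let $K$ be the splitting field of $\psi_p^2$, let $S$ be admissible for $(p,K)$ and put $s=[K:\mathbb{Q}](\#S+2)$. Choose distinct roots $\alpha_1,\alpha_2,\alpha_3$ of $\psi_p^2$. The polynomials
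\[
w_1=(\alpha_2-\alpha_3)(x-\alpha_1), \quad w_2=(\alpha_3-\alpha_1)(x-\alpha_2), \quad w_3=(\alpha_1-\alpha_2)(x-\alpha_3)
\]
have sum zero, so
\begin{equation} \label{fg}
g^2=f+1, \quad \textrm{where } f=-\frac{4w_1w_2}{w_3^2} \textrm{ and } g=\frac{w_1-w_2}{w_3}.
\end{equation}
Let $\eta$ and $c$ be as in (\ref{height}) for this $f$. By Lemma \ref{many}, computing $B_p,B_{p^2},\ldots$ in turn produces an $a=p^e$, with $e \ge 1$, such that $B_a$ has $t=2s+4$ distinct prime factors $q_1,\ldots,q_t$ not dividing $2p$. Set
\begin{equation} \label{l0}
l_0=\max\left\{(1800s)^2,\ \max S,\ 2\log_2B_{pa},\ 2\log_2\frac{6c+1}{\eta}\right\}.
\end{equation}
Suppose, for a contradiction, that $B_m=z^l$ for a prime $l>l_0$.

\smallskip
\emph{The index has many divisors.} By Lemma \ref{val}, $p \mid B_m$ and $p^2 \mid B_p$, so
\[
l \le \ord_p(B_m) \le \ord_p(B_{pm})=\ord_p(B_p)+\ord_p(m).
\]
Also $\ord_p(B_p)+e=\ord_p(B_{pa})<l/2$. Thus $\ord_p(m)>l/2+e$. In particular $a \mid m$, so each $q_i$ divides $B_m$ and
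\[
l \le \ord_{q_i}(B_m)=\ord_{q_i}(B_a)+\ord_{q_i}(m)<l/2+\ord_{q_i}(m).
\]
Hence $paM \mid m$, where $M=(q_1 \cdots q_t)^{(l-1)/2}$. Consider the integers
\[
n=\frac{m}{pk}, \quad \textrm{where } k \ge 1 \textrm{ divides } M.
\]
There are more than $(l/2)^t$ of them, and each satisfies $a \mid n$ and $n^2>2^l$.

\smallskip
\emph{Each divisor gives a point.} Fix such an $n$, and let $\mathfrak{q}$ be a prime of $\mathcal{O}_S$, lying above $q$. We claim that $l$ divides $\ord_{\mathfrak{q}}(f(x(nP)))$. If $q \mid B_n$ then the three numbers $w_i(x(nP))$ have equal valuation, so $f(x(nP))$ is a unit at $\mathfrak{q}$. If $q \nmid B_n$ then $q$ is none of the $q_i$, because $B_a \mid B_n$. So $q \nmid 2k$, and Lemma \ref{val} shows that $\ord_q(B_{pn})$ is either $0$ or $\ord_q(B_m)$. Both are multiples of $l$, and the claim follows from Lemma \ref{root} with $Q=nP$.

The ring $\mathcal{O}_S$ is principal and its unit group is generated by at most $s$ elements. Therefore
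\[
f(x(nP))=uX_n^l,
\]
where $X_n \in K$ and $u$ lies in a set of at most $l^s$ units which is independent of $n$. By (\ref{fg}), the point $\bigl(X_n,g(x(nP))\bigr)$ belongs to $C_u(K)$.

\smallskip
\emph{There are too many points.} Since $q_1 \cdots q_t \le B_{pa}<2^{l/2}$, we have $1+\log_2M \le l^2/4$. So the integers $n$ are covered by at most $l^2/4$ intervals $[\nu,2\nu)$ with $\nu^2>2^l$. By the pigeonhole principle, at least
\[
\frac{(l/2)^{2s+4}}{l^s \cdot l^2/4} \ge \frac{l^2}{4}
\]
of them share the same $u$ and the same $\nu$. The $x(nP)$ are distinct and $f$ has degree $2$, so these $n$ give at least $l^2/8$ distinct values of $X_n$.

Fix an $l$th root of $u$. The isomorphism $(x,y) \mapsto (u^{1/l}x,y)$ from $C_u$ to $C_1$ sends our points to points whose first coordinates $x_n$ satisfy $x_n^l=f(x(nP))$. By (\ref{height}),
\[
\eta\nu^2-c \le l\,h(x_n) \le 4\eta\nu^2+c.
\]
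By (\ref{l0}), $\eta\nu^2>\eta 2^l>(6c+1)2^{l/2} \ge 6c+l^2$. So $H=(\eta\nu^2-c)/l$ satisfies $H \ge l$ and $H \le h(x_n) \le 5H$. Propositions \ref{lower} and \ref{upper} now give
\[
\frac{l^2}{600} \le \rank J_u(K) \le 3sl\log_2l \le 3sl^{3/2}.
\]
Thus $l \le (1800s)^2$, a contradiction. This proves the bound $l \le l_0$.

\smallskip
\emph{A fixed exponent.} It remains to show that, for a given prime $l$, only finitely many $B_m$ are $l$th powers. Now take $K$ to be a number field over which $E[2]$ and a point $R$ with $2R=P$ are rational, and take $S$ admissible for $(2,K)$. If $B_m$ is an $l$th power then Lemma \ref{root}, with $Q=mR$, shows that $x(mR)$ is the first coordinate of a $K$-rational point on one of the curves
\[
uy^{2l}=\psi_2^2(x),
\]
where $u$ runs over representatives of the finite group $\mathcal{O}_S^*/\mathcal{O}_S^{*2l}$. Each curve is a cover of the $x$-line of degree $2l \ge 4$ which is totally ramified over three points, so has genus at least $2$. By Faltings' theorem \cite{Fal}, such a curve has finitely many points over $K$. Since the $x(mR)$ are distinct for $m \ge 1$, the proof is complete.
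\end{proof}

\begin{rem} \rm
It matters that $f$ has neither a zero nor a pole at $x=\infty$. This keeps the primes $q_i$ out of $u$, so that increasing $t$ gives more points but no more curves. Any prime $p$ supplies the three roots needed to define $f$, which is why $2$ and $3$ play no special role.
\end{rem}

\begin{rem} \rm
As in \cite{Rey}, the bound for the exponent is effective, while Faltings' theorem gives no bound for the index $m$. The case $B_1=1$ is not covered, since nothing then forces $m$ to be composite.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Alf} A. Alfaraj, \emph{On the finiteness of perfect powers in elliptic divisibility sequences}, arXiv:2112.09758.

\bibitem{Alo} N. Alon, \emph{Perturbed identity matrices have high rank: proof and applications}, Combin. Probab. Comput. \textbf{18} (2009), 3--15.

\bibitem{BD} M. A. Bennett and S. R. Dahmen, \emph{Klein forms and the generalized superelliptic equation}, Ann. of Math. (2) \textbf{177} (2013), 171--239.

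\bibitem{BMS} Y. Bugeaud, M. Mignotte and S. Siksek, \emph{Classical and modular approaches to exponential Diophantine equations. I. Fibonacci and Lucas perfect powers}, Ann. of Math. (2) \textbf{163} (2006), 969--1018.

\bibitem{ERS} G. Everest, J. Reynolds and S. Stevens, \emph{On the denominators of rational points on elliptic curves}, Bull. Lond. Math. Soc. \textbf{39} (2007), 762--770.

\bibitem{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{GP} N. Garcia-Fritz and H. Pasten, \emph{Effective Mordell for curves with enough automorphisms}, arXiv:2503.10443.

\bibitem{Mum} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965), 1007--1016.

\bibitem{Neu} J. Neukirch, \emph{Algebraic number theory}, Grundlehren Math. Wiss., vol. 322, Springer, 1999.

\bibitem{NS} M. Nowroozi and S. Siksek, \emph{Perfect powers in elliptic divisibility sequences}, Bull. Lond. Math. Soc. \textbf{56} (2024); arXiv:2312.08997.

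\bibitem{Rey} J. Reynolds, \emph{Perfect powers in elliptic divisibility sequences}, J. Number Theory \textbf{132} (2012), 998--1015; arXiv:1101.2949.

\bibitem{Sch} E. F. Schaefer, \emph{$2$-descent on the Jacobians of hyperelliptic curves}, J. Number Theory \textbf{51} (1995), 219--232.

\bibitem{Ser} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem{Sil} J. H. Silverman, \emph{Wieferich's criterion and the $abc$-conjecture}, J. Number Theory \textbf{30} (1988), 226--237.

\bibitem{AEC} J. H. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Grad. Texts in Math., vol. 106, Springer, 2009.

\bibitem{Sto} M. Stoll, \emph{Implementing $2$-descent for Jacobians of hyperelliptic curves}, Acta Arith. \textbf{98} (2001), 245--277.

\bibitem{YYZ} J. Yu, X. Yuan and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

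\end{thebibliography}
\end{document}
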